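\documentclass[twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{prop}[thm]{\sc Proposition}
\theoremstyle{remark}
\newtheorem*{defin}{Definition}
\newtheorem*{ex}{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
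\end{center}

\begin{center}
{\large\bf Rank Conditions and Defining Equations for\\[1ex]
Orbit Closures of Modules and of Invariant Subspaces}

\bigskip
\parbox{10cm}{\footnotesize{\bf Abstract:}
We determine the ideal of the orbit closure of any module which cogenerates only
finitely many indecomposables, in arbitrary characteristic. It is generated by
coefficients of minors of explicit matrices with one parameter. The result covers all
representation-finite algebras and the invariant subspaces classified by arc diagrams.
For Dynkin quivers ordinary minors suffice. This proves the conjecture that the rank
schemes of Riedtmann and Zwara are reduced in types $\mathbb D$ and $\mathbb E$.}

\medskip
\parbox{10cm}{\footnotesize{\bf MSC 2020:} Primary: 14L30, 16G20,
Secondary: 13A50, 14M12, 16G60, 47A15}

\medskip
\parbox{10cm}{\footnotesize{\bf Key words:} degenerations, orbit closures, rank schemes,
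Dynkin quivers, nilpotent operators, invariant subspaces}
\end{center}

\section{Introduction}

For the invariant subspaces classified by arc diagrams \cite{KS}, and for modules over
representation-finite algebras \cite{Zw}, the closure of an orbit is known as a set: it is
given by inequalities between ranks of matrices. We determine the ideal of this closure.
For Dynkin quivers it is generated by the minors which express the inequalities.

\subsection{Rank conditions}

Let $k$ be an algebraically closed field of any characteristic, and let $A$ be a basic finite
dimensional $k$-algebra with a complete set $e_1,\dots,e_n$ of primitive orthogonal
idempotents. Modules are finite dimensional left modules, and $[X,Y]=\dim\Hom_A(X,Y)$.

For a dimension vector $d$, let $\rep_A(d)$ be the affine scheme of $A$-module structures on
$\bigoplus_i k^{d_i}$ in which $e_i$ acts as the $i$-th projection. For a point $M$, we denote
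by $O_M$ its orbit under $\GL(d)=\prod_i\GL(d_i)$, and by $I_M\subset k[\rep_A(d)]$ the ideal of
all functions vanishing on $O_M$. The letter $N$ stands for the generic module. Thus
$a\in e_jAe_i$ acts on $N$ by a $d_j\times d_i$ matrix $a(N)$ with entries in $k[\rep_A(d)]$.

A map $\varphi:P_1\to P_0$ between projective modules can be written as a matrix over $A$, so
$\varphi(N)=\Hom(\varphi,N)$ is also a matrix of functions. If $X$ is the cokernel of
$\varphi$, then $\Hom(X,M)$ is the kernel of $\varphi(M)$. Hence the hom order compares the
ranks of these matrices. The {\it rank scheme} $\mathcal C_M$ of \cite{RZ} is defined by the
minors of $\varphi(N)$ of size $1+\rank\varphi(M)$, for all $\varphi$. If $A$ is
representation-finite, it has the same points as $\overline O_M$. We ask:

\begin{itemize}
\item[Q1:] If $A$ is the path algebra of a Dynkin quiver, do these minors generate $I_M$?
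\item[Q2:] Which functions generate $I_M$ for an arbitrary representation-finite algebra, or
for an invariant subspace of a nilpotent operator?
\end{itemize}

\begin{ex}
Let $A=k[T]/(T^2)$ and $M=A$. For a $2\times2$ matrix $N$, the rank conditions are $N^2=0$ and
$\det N=0$. These quadrics do not generate the trace, which lies in $I_M$. So Q2 requires
further equations.
\end{ex}

\subsection{Minors with a parameter}

For a square matrix $z$ we write $\det(1+tz)=\sum_r\sigma_r(z)t^r$. For a module $X$ we fix a
projective presentation
$$P_1\stackrel\varphi\longrightarrow P_0\longrightarrow X\longrightarrow0$$
in which $P_0$ is the projective cover, and we put
$$v_X\;=\;\rank\varphi(M)\;=\;[P_0,M]-[X,M].$$

\begin{defin}
The {\it equations of $M$} are the following functions on $\rep_A(d)$.
\begin{itemize}
\item[\bf(E1)] The functions $\sigma_r(a(N))$, where $r\geq1$ and $a\in e_i(\rad A)e_i$.
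\item[\bf(E2)] For a module $X$ and a nilpotent $\theta\in\End(P_0)$ which preserves
$\im\varphi$: the coefficients of $t^j$ in the $s\times s$ minors of
$$\varphi(N)\,\big(1+t\,\theta(N)\big)^{-1},\qquad\text{whenever } s+j>v_X.$$
\end{itemize}
\end{defin}

For $\theta=0$, the equations {\bf(E2)} are the rank condition for $\varphi$.

\subsection{Main results}

Let $\Sub M$ be the category of all submodules of finite direct sums of copies of $M$. We call
$M$ {\it sub-finite} if $\Sub M$ has only finitely many indecomposables, up to isomorphism.
Over a representation-finite algebra every module is sub-finite. Recall that $X$ is a
{\it brick} if $\End(X)=k$. The answer to Q2 is as follows.

\begin{thm}\label{thm-main}
Let $M$ be a sub-finite module. The ideal $I_M$ is generated by the equations {\bf(E1)} and
{\bf(E2)}, where $X$ runs through the indecomposables in $\Sub M$. If $X$ is a brick, then only
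$\theta=0$ is needed for $X$.
\end{thm}

As a consequence, the answer to Q1 is Yes.

\begin{thm}\label{thm-rank}
Let $M$ be sub-finite, and suppose that all indecomposables in $\Sub M$ are bricks. Then $I_M$ is
generated by the minors of size $v_X+1$ of the matrices $\varphi(N)$, where $X$ runs through these
bricks. Hence $\mathcal C_M=\overline O_M$ as schemes. This holds in particular for
\begin{enumerate}
\item every representation of a Dynkin quiver,
\item every module over a representation-directed algebra,
\item every direct sum of modules from preprojective components, over any algebra.
\end{enumerate}
\end{thm}

\begin{ex}
For the quiver $\mathbb D_4$ with three arrows $a,b,c$ ending in the central vertex, every orbit
closure has its ideal generated by minors of the eight matrices
$$a,\quad b,\quad c,\quad (a\;\,b),\quad(a\;\,c),\quad(b\;\,c),\quad(a\;\,b\;\,c),\quad
\begin{pmatrix}a&b&0\\0&b&c\end{pmatrix}.$$
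\end{ex}

\subsection{Invariant subspaces of linear operators}

For a partition $\alpha$ let $N_\alpha=\bigoplus_ik[T]/(T^{\alpha_i})$. An embedding
$f:N_\alpha\to N_\beta$ is a module $M$ over the algebra $\Lambda$ of triangular $2\times2$
matrices with entries in $k[T]/(T^{\beta_1})$. Let $G_f$ be the orbit of $f$ under
$\Aut N_\alpha\times\Aut N_\beta$. For $\alpha_1\leq2$, Kosakowska and Schmidmeier \cite{KS}
describe by moves on arc diagrams which embeddings with the same cokernel lie in
$\overline G_f$. We obtain the equations.

\begin{thm}\label{thm-arc}
Suppose $\alpha_1\leq2$ or $\beta_1\leq5$. The ideal of the closure of $G_f$ in the vector space
$\Hom_{k[T]}(N_\alpha,N_\beta)$ is generated by the restrictions of the equations {\bf(E2)},
where $X$ runs through the indecomposables in $\Sub M$.
\end{thm}

For $\alpha_1\leq2$ these $X$ are pickets and bipickets, and the numbers $v_X$ can be computed
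from the table in \cite[Section~4.1]{KS}.

\subsection{History and related results}

Rank conditions describe orbit closures as sets for representation-directed algebras
\cite{Bo}, and more generally for representation-finite algebras \cite{Zw}. Carlson's example in
\cite{Ri} shows that this fails for arbitrary algebras.

Question Q1 was answered by Lakshmibai and Magyar \cite{LM} for equioriented quivers of type
$\mathbb A$, and by Riedtmann and Zwara \cite{RZ} for all orientations. L\H orincz and Weyman
\cite{LW} construct free resolutions for the orbit closures of 1-step representations.
Bobi\'nski and Zwara \cite{BZ} record the equality $\mathcal C_M=\overline O_M$ as a conjecture
for types $\mathbb D$ and $\mathbb E$, and prove that in type $\mathbb D$ both schemes have the same
tangent spaces. To our knowledge the conjecture has remained open in both types.

Minors with a parameter were proposed by Tanisaki \cite{Ta} as equations for conjugacy classes of
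nilpotent matrices. Weyman \cite{We} proved in characteristic zero that they generate the ideal.
Theorem~\ref{thm-main} extends this theorem from $k[T]/(T^m)$ to all representation-finite
algebras, see Section~\ref{sec-examples}.

Our strategy goes back to Kraft and Procesi \cite{KP}, and to Donkin \cite{Do90} in positive
characteristic: the orbit closure is written as a quotient of a variety of representations of a
larger algebra. For representation-finite $A$, the algebra we use is essentially the projective
quotient algebra of Crawley-Boevey and Sauter \cite{CS}, who generalize \cite{CFR} and obtain from it
desingularizations of orbit closures. To get equations one has to show that the quotient is
reduced as a scheme. Kraft and Procesi work with a normal complete intersection, which is not
available here. Instead we compare a Koszul complex with its restriction to a smooth open set. The
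weight computation on strata in Lemma~\ref{lem-strata} follows the method of Teleman \cite{Te}. The
main new step is Lemma~\ref{lem-negligible}, which removes these strata without any positivity
assumption on a quadratic form.

\subsection{Organization of this paper}

Section~\ref{sec-notation} fixes notation and states the results from invariant theory which we
use. In Section~\ref{sec-algebra} we attach to $M$ an algebra of global dimension at most two and a
smooth variety $Y$ of modules over it. Section~\ref{sec-vanishing} contains the comparison theorem
for Koszul complexes. In Section~\ref{sec-equations} we use it to compute the invariant functions
on $Y$, and we deduce the three theorems.

\section{Notation and definitions}\label{sec-notation}

\subsection{Two remarks on the equations}

\begin{lem}\label{lem-valid}
The equations {\bf(E1)} and {\bf(E2)} lie in $I_M$.
\end{lem}

\begin{proof}
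Let $M'\cong M$. Elements of $\rad A$ act nilpotently on $M'$, which gives {\bf(E1)}. The kernel
$\Hom(X,M')$ of $\varphi(M')$ is stable under $\theta(M')$. Hence the matrix in {\bf(E2)} has at $M'$
the form $\beta(1+t\bar\theta)^{-1}\alpha$, where $\alpha,\beta$ are linear maps and $\bar\theta$ is
a nilpotent operator on a space of dimension $v_X$. Since $\det(1+t\bar\theta)=1$, an $s\times s$
minor of $(1+t\bar\theta)^{-1}$ is up to sign a minor of $1+t\bar\theta$ of size $v_X-s$. So it has
degree at most $v_X-s$. Now apply the Cauchy--Binet formula.
\end{proof}

\begin{lem}\label{lem-faithful}
It suffices to prove Theorem~\ref{thm-main} for faithful modules.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the annihilator of $M$ and $\bar A=A/\mathfrak a$. If $d_i\neq0$, then
$X=\bar Ae_i$ is an indecomposable in $\Sub M$ with $\im\varphi=\mathfrak ae_i$ and $v_X=0$. So the
rank conditions for these $X$ generate the ideal of $\rep_{\bar A}(d)$ in $\rep_A(d)$.

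For $X\in\Sub M$, use over $\bar A$ the reduction of the given presentation. Every equation for
$\bar A$ is then the image of an equation for $A$, obtained by lifting $a$ or $\theta$. Indeed, a lift
of $\theta$ preserves $\im\varphi$ and is nilpotent, because
$\mathfrak aP_0\subset\im\varphi\subset\rad P_0$.
\end{proof}

\subsection{Quivers with relations}

Let $\Gamma$ be a finite quiver. An arrow $a$ starts in $a^-$ and ends in $a^+$. Paths are composed
from right to left, and a {\it cycle} is a closed path of positive length. A {\it relation} $\rho$ is a
linear combination, possibly zero, of paths of positive length from a vertex $\rho^-$ to a vertex
$\rho^+$. Let $R$ be a finite family of relations. For a dimension vector $v$ put $L_x=k^{v_x}$ and
$$\V(v)=\bigoplus_a\Hom(L_{a^-},L_{a^+}),\qquad
\E(v)=\bigoplus_{\rho\in R}\Hom(L_{\rho^-},L_{\rho^+}).$$
Evaluation of the relations is a $\GL(v)$-equivariant map $\V(v)\to\E(v)$. We denote by
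$K(v)=\cO_{\V(v)}\otimes\bigwedge^\bullet\E(v)^*$ its Koszul complex, placed in degrees $\leq0$.

For a set $S$ of vertices, let $G_S=\prod_{x\in S}\GL(L_x)$. Let $\V^S(v)$ be the open set of those
representations which are generated by the spaces $L_y$ with $y\notin S$. We put
$$c_x(v)\;=\;v_x-\sum_{a^+=x}v_{a^-}+\sum_{\rho^+=x}v_{\rho^-}.$$
A weight of $G_S$ has $v_x$ coordinates at the vertex $x$; the weights of $L_x$ are the unit vectors.
A finite dimensional rational $G_S$-module is {\it $v$-admissible} if in each of its weights all
coordinates at $x$ are at least $c_x(v)$, for every $x\in S$.

We write $H_G^*(Z,C)$ for the cohomology of the quotient stack $[Z/G]$ with coefficients in a bounded
complex $C$ of equivariant quasi-coherent sheaves. For affine $Z$ this is the rational
hypercohomology of $G$ in the complex of global sections. It commutes with filtered colimits.

\subsection{Results from invariant theory}

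\begin{thm}\label{thm-cited}
Let $\Gamma$ be a finite quiver and let $v\leq w$ be dimension vectors.
\begin{enumerate}
\item {\rm(Donkin \cite{Do94})} The algebra $k[\V(v)]^{\GL(v)}$ is generated by the functions
$\sigma_r(p)$, where $p$ is a cycle and $r\geq1$.
\item {\rm(Zubkov \cite{Zu})} The restriction $k[\V(w)]^{\GL(w)}\to k[\V(v)]^{\GL(v)}$, given by
extending representations by zero, is onto. Its kernel is generated by the functions $\sigma_r(z)$, where
$z$ is a linear combination of cycles at a vertex $x$ and $r>v_x$.
\end{enumerate}
\end{thm}

We need the version in which the group acts only at the vertices in $S$.

\begin{cor}\label{cor-frozen}
Suppose $v\leq w$, and $v_y=w_y$ for $y\notin S$.
\begin{enumerate}
\item The algebra $k[\V(v)]^{G_S}$ is generated by the matrix entries of paths with both ends outside $S$,
and by the $\sigma_r(p)$ for cycles $p$ inside $S$.
\item The restriction $k[\V(w)]^{G_S}\to k[\V(v)]^{G_S}$ is onto. Its kernel is generated by functions
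$$\sigma_r(\nu+\alpha U\beta),\qquad r>v_x,\quad x\in S.$$
Here $\nu$ is a linear combination of cycles at $x$ inside $S$, $\alpha$ is a row of paths from vertices
outside $S$ to $x$, $\beta$ is a column of paths from $x$ to vertices outside $S$, and $U$ is a matrix of
invariant functions.
\end{enumerate}
\end{cor}

\begin{proof}
Replace all vertices outside $S$ by one vertex $\infty$ of dimension $1$, and replace each arrow which meets them
by its columns, rows or entries. This changes neither $\V(v)$ nor the invariants, as scalars act trivially. A cycle
at $x$ which passes through $\infty$ is the product of a column of a path to $x$, an invariant scalar, and a row
of a path from $x$. Now apply Theorem~\ref{thm-cited}.
\end{proof}

Call a rational $G_S$-module {\it good} if it has a good filtration. Good modules have no higher cohomology.
Tensor products, direct sums and summands of good modules are good, and so is the cokernel of an injection between
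good modules \cite[II.4]{Ja}. The homogeneous components of $k[\V(v)]$ and $k[\E(v)]$ are good \cite{Do94}. In
characteristic zero every module is good.

\section{From modules to an algebra of global dimension two}\label{sec-algebra}

In this section $M$ is faithful and sub-finite. In particular, $\Sub M$ contains the projective modules.

\subsection{The category $\cH$}

The objects of $\cH$ are the pairs $(P,\Omega)$, where $P$ is projective and $\Omega\subset P$ is a submodule with
$P/\Omega\in\Sub M$. A morphism $(P,\Omega)\to(P',\Omega')$ is a homomorphism $\Omega\to\Omega'$ which can be
extended to $P\to P'$.

Every object is a direct sum of objects $(Ae_i,Ae_i)$ and $H_X=(P_0,\im\varphi)$, where $X\in\Sub M$ is
indecomposable and not projective. An endomorphism of $P_0$ which preserves $\im\varphi$ is invertible or nilpotent,
since this is true on $X$. So $H_X$ has a local endomorphism ring.

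Choose representatives $H_x$ of the finitely many indecomposables, including the objects $(Ae_i,Ae_i)$. The indices
of the latter are called {\it frozen}, and $S$ is the set of the other indices. For $x\in S$ we take $H_x$ of the
form $H_X$. Put
$$B=\End_{\cH}\Big(\bigoplus_xH_x\Big)^{\rm op},$$
and let $e\in B$ be the sum of the frozen idempotents. Then $eBe=A$, and $B$-modules are contravariant functors on
$\cH$. We define the $B$-module $L_M$ by
$$L_M(P,\Omega)=\{\text{maps $\Omega\to M$ which extend to $P$}\}=\Hom(P,M)/\Hom(P/\Omega,M).$$
Thus $eL_M=M$ and $\dim L_M(H_X)=v_X$.

\begin{lem}\label{lem-B}
\begin{enumerate}
\item The algebra $B$ has global dimension at most $2$.
\item The indices can be ordered so that $e_x(\rad B)e_x\subset\sum_{y<x}Be_yB$ for all $x$.
\item If a $B$-module $L$ is generated by $eL$, then $\Ext^2_B(-,L)=0$.
\item The module $L_M$ is generated by $eL_M$, has projective dimension at most $1$, and satisfies
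$\Ext^1_B(L_M,L_M)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $f:(P,\Omega)\to(P',\Omega')$ be a morphism. The module $P/\ker f$ embeds in $P/\Omega\oplus P'$, so
$(P,\ker f)$ is an object of $\cH$. It is a kernel of $f$. Hence every $B$-module $F$ has a projective resolution
$$0\to\Hom(-,(P,\ker f))\to\Hom(-,(P,\Omega))\to\Hom(-,(P',\Omega'))\to F\to0.$$

2. We adapt an argument from \cite{DR}. Order the indecomposables by the length of $\Omega$. If $f$ is a nonzero
radical endomorphism with $f^m=0\neq f^{m-1}$, then $f$ factors through the kernel of $f^{m-1}$. All summands of this
kernel come earlier in the order.

3. Let $Q$ be projective. The map
$\Hom((P,\Omega),(Q,Q))\to\Hom((P,\ker f),(Q,Q))$ is onto, since both spaces are quotients of $\Hom(P,Q)$. By the
resolution in part~1, the claim holds for $L=\Hom(-,(Q,Q))$. It passes to quotients, because $\Ext^2_B(F,-)$ is right
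exact.

4. Write $M=P/\Omega$ with $P$ projective. Then
$$0\to\Hom(-,(P,\Omega))\to\Hom(-,(P,P))\to L_M\to0$$
is exact. So $\Ext^1_B(L_M,L_M)$ is the cokernel of $L_M(P,P)\to L_M(P,\Omega)$, which is zero.
\end{proof}

\subsection{A presentation of $B$}

In the next lemma, tensor products are taken over the span of the vertices.

\begin{lem}\label{lem-presentation}
There is a presentation $B=k\Gamma/(R)$, with the indices $x$ as vertices and with all arrows mapping to $\rad B$, for which
the natural complex
\begin{equation}\label{eq-resolution}
0\to B\otimes kR\otimes B\to B\otimes k\Gamma_1\otimes B\to B\otimes B\to B\to0
\end{equation}
is exact. Here $kR$ and $k\Gamma_1$ have the relations and the arrows as bases.
\end{lem}

\begin{proof}
For any presentation $B=k\Gamma/I$ there is the standard exact sequence
\begin{equation}\label{eq-standard}
0\to I/I^2\to B\otimes k\Gamma_1\otimes B\to B\otimes B\to B\to0.
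\end{equation}
Start with the ordinary quiver of $B$. The projective dimension of $B$ as a bimodule equals its global dimension \cite{Ha}, so
$I/I^2$ is a projective bimodule. Choose $R\subset I$ such that $B\otimes kR\otimes B\to I/I^2$ is bijective. Then $I=(R)+I^2$.

It may happen that $I\neq(R)$, and we correct this by a localization trick. Let $g$ be a finite column of relations which generate
$I$ as a left ideal. Then $g\equiv\Theta g$ modulo $(R)$, for a square matrix $\Theta$ of relations in $I$. For each entry of
$\Theta$ add a parallel arrow which maps to $0$ in $B$, and let $\Xi$ be the matrix of the new arrows. Add the entries of
$\Xi-\Theta-\Xi\Theta$ to $R$. Modulo the enlarged family we have $(1+\Xi)(1-\Theta)=1$. This gives $g=0$, then $\Theta=0$, and
then $\Xi=0$.

So the enlarged family generates the new kernel $I'$, and $B\otimes kR\otimes B\to I'/I'^2$ is onto. New arrows and new relations
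correspond bijectively and have the same end points. By \eqref{eq-standard}, both sides of this map have grown by the same
dimension. Hence it is bijective.
\end{proof}

We fix such a presentation. By Lemma~\ref{lem-B}.2, applied to the smallest element of $\Sigma$, it has the following property.

\begin{itemize}
\item[\bf(H)] Every nonempty set $\Sigma$ of vertices contains a vertex $x$ such that all cycles at $x$ lie in the ideal
generated by $R$ and by the vertices outside $\Sigma$.
\end{itemize}

Let $v$ be the dimension vector of $L_M$, and let $Y\subset\V^S(v)$ be the zero scheme of the relations.

\begin{lem}\label{lem-Y}
The scheme $Y$ is smooth, and on $\V^S(v)$ the complex $K(v)$ is a resolution of $\cO_Y$. The $\GL(v)$-orbit of $L_M$ is open in
$Y$. Moreover, $c_x(v)\leq0$ for all $x\in S$.
\end{lem}

\begin{proof}
By \eqref{eq-resolution}, the groups $\Ext_B^*(L,L')$ are computed by the complex
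$$\bigoplus_x\Hom(L_x,L'_x)\to\bigoplus_a\Hom(L_{a^-},L'_{a^+})\to\bigoplus_\rho\Hom(L_{\rho^-},L'_{\rho^+}).$$
For $L=L'\in Y$ the two maps are the differentials of the orbit map and of $\V(v)\to\E(v)$. The second one is onto by
Lemma~\ref{lem-B}.3, which gives the first statement. The orbit of $L_M$ is open since $\Ext^1_B(L_M,L_M)=0$.

For $L=L_M$ and $L'$ simple at $x\in S$, the Euler characteristic of the complex is $c_x(v)$. By Lemma~\ref{lem-B}.4 the groups
$\Hom$ and $\Ext^2$ vanish in this case.
\end{proof}

\section{When does restriction to $\V^S$ preserve cohomology?}\label{sec-vanishing}

In this section $(\Gamma,R)$, $S$ and $v$ are arbitrary. We prove:

\begin{thm}\label{thm-restriction}
Suppose $(\Gamma,R)$ satisfies {\bf(H)}. For every $v$-admissible $G_S$-module $F$, the restriction map
\begin{equation}\label{eq-restriction}
H^*_{G_S}\big(\V(v),K(v)\otimes F\big)\longrightarrow H^*_{G_S}\big(\V^S(v),K(v)\otimes F\big)
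\end{equation}
is bijective.
\end{thm}

Call a dimension vector $u$ {\it negligible} if $H^*_{\GL(u)}(\V(u),K(u)\otimes F)=0$ for every $u$-admissible $\GL(u)$-module $F$.
The theorem follows from the next two lemmas. The first one does not use {\bf(H)}.

\subsection{The strata}

\begin{lem}\label{lem-strata}
If every nonzero $u$ with support in $S$ is negligible, then \eqref{eq-restriction} is bijective for all $v$ and all $v$-admissible $F$.
\end{lem}

\begin{proof}
For $u$ with support in $S$, let $Z_u\subset\V(v)$ be the set of representations in which the spaces outside $S$ generate a
subrepresentation of dimension vector $v'=v-u$. Thus $Z_0=\V^S(v)$. The other $Z_u$ can be removed one after another, maximal $u$ first, so
that each is closed in what remains. It suffices to show that for $u\neq0$ the equivariant local cohomology of $K(v)\otimes F$ along $Z_u$
vanishes.

\smallskip
{\bf Step 1.} Fix decompositions $L_x=L'_x\oplus U_x$ with $\dim U_x=u_x$. Let $\mathbf P\subset G_S$ be the stabilizer of $L'$. Let $T$ be the
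set of representations for which $L'$ is the subrepresentation generated by the spaces outside $S$. This is an open subset of a linear subspace of
$\V(v)$.

On $Z_u$ the generated subspace is the image of a matrix of constant rank, so it depends algebraically on the point. Hence
$Z_u\cong G_S\times^{\mathbf P}T$ is smooth. On $T$, its normal bundle $\cN$ is given by an exact sequence
\begin{equation}\label{eq-normal}
0\to\cO_T\otimes\bigoplus_x\Hom(L'_x,U_x)\to\cO_T\otimes\bigoplus_a\Hom(L'_{a^-},U_{a^+})\to\cN\to0.
\end{equation}
The local cohomology sheaves of $\cO$ along $Z_u$ are concentrated in one degree. The nonzero one has an exhaustive filtration with quotients
$\det\cN\otimes\cN^{(m)}$, $m\geq0$, where $\cN^{(m)}=(\Sym^m\cN^*)^*$ is the divided power.

Call a module {\it positive} if its weights have nonnegative coordinates at all $U_x$. We claim that
$$H^*_{\mathbf P}\big(T,K(v)\otimes F\otimes\det\cN\otimes\cN^{(m)}\otimes\Phi\big)=0$$
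for all $m$ and all finite dimensional positive $\mathbf P$-modules $\Phi$. This will prove the lemma. The two modules in \eqref{eq-normal} are positive.
The $m$-th divided power of the middle term has a filtration whose quotients are the tensor products of $\cN^{(m-i)}$ with the $i$-th divided power of the
left term. By induction on $m$ it is therefore enough to treat $m=0$.

\smallskip
{\bf Step 2.} On $T$ the relations take block triangular values, and the diagonal blocks are the values on $L'$ and on $U=L/L'$. Hence $K(v)|_T$ has a finite
$\mathbf P$-equivariant filtration by subcomplexes whose quotients are shifts of
$$\big(K(v')\boxtimes K(u)\big)\otimes\bigwedge\nolimits^i\Big(\bigoplus_\rho L'_{\rho^-}\otimes U_{\rho^+}^*\Big)
\otimes\bigwedge\nolimits^j\Big(\bigoplus_\rho U_{\rho^-}\otimes(L'_{\rho^+})^*\Big).$$
The first factor is pulled back along $T\to\V^S(v')\times\V(u)$, and the last factor is positive.

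In a weight of the middle factor, the coordinates at $U_x$ are at least $-\sum_{\rho^+=x}v'_{\rho^-}$. By \eqref{eq-normal}, $\det\cN$ is a character whose
coordinates at $U_x$ equal $\sum_{a^+=x}v'_{a^-}-v'_x$. These two numbers add up to $-c_x(v')$. As $F$ is admissible, it remains to show that
$$H^*_{\mathbf P}\big(T,(K(v')\boxtimes K(u))\otimes F'\big)=0$$
whenever the coordinates at $U_x$ of all weights of $F'$ are at least $c_x(v)-c_x(v')=c_x(u)$.

\smallskip
{\bf Step 3.} Let $\mathbf L=G'\times\GL(u)$ be the Levi factor of $\mathbf P$, where $G'=\prod_{x\in S}\GL(L'_x)$. As $\mathbf L$-varieties, the unipotent
radical of $\mathbf P$ is $\mathbf R=\bigoplus_{x\in S}\Hom(U_x,L'_x)$, and
$$T=\V^S(v')\times\V(u)\times T_1,\qquad T_1=\bigoplus_a\Hom(U_{a^-},L'_{a^+}).$$
The spectral sequence of the smooth cover $[T/\mathbf L]\to[T/\mathbf P]$ converges to the cohomology in question. Its initial terms are
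$$H^*_{\mathbf L}\Big(\V^S(v')\times\V(u),\;(K(v')\boxtimes K(u))\otimes F'\otimes k[T_1]\otimes k[\mathbf R]^{\otimes j}\Big),\qquad j\geq0.$$
Both $k[T_1]$ and $k[\mathbf R]$ are positive. So the coefficient module is a union of finite dimensional modules whose composition factors have the form
$F_1\boxtimes F_2$, with $F_2$ a $u$-admissible $\GL(u)$-module. Since $u$ is negligible, all terms vanish by the K\"unneth formula.
\end{proof}

\subsection{Removing one vertex}

\begin{lem}\label{lem-negligible}
If $(\Gamma,R)$ satisfies {\bf(H)}, then every nonzero $u$ is negligible.
\end{lem}

\begin{proof}
We use induction on the size of the support $\Sigma$ of $u$. We may delete all vertices outside $\Sigma$. By {\bf(H)} there is then a vertex $x$ such that all cycles at
$x$ lie in $(R)$. Put $S=\Sigma\setminus\{x\}$, $G=\GL(u)$, $\V=\V(u)$ and $K=K(u)$, and let $F$ be $u$-admissible.

\smallskip
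{\bf The set-up.} Put
$$L_{\rm in}=\bigoplus_{a^+=x}L_{a^-},\qquad L_{\rm rel}=\bigoplus_{\rho^+=x}L_{\rho^-},\qquad\kappa=\dim L_{\rm rel}-\dim L_{\rm in},$$
so that $c_x(u)=u_x+\kappa$. Let $\Gamma^\circ$ be obtained from $\Gamma$ by deleting the arrows which end in $x$. Then
$\V=\V^\circ\times\Hom(L_{\rm in},L_x)$, where $\V^\circ$ is the representation space of $\Gamma^\circ$. We write its points as $(L,b)$. Whether $(L,b)$ lies in
$\V^S$, that is, whether it is generated by $L_x$, depends only on $L$.

Give degree $1$ to the arrows which end in $x$, and degree $0$ to the others. For a relation with $\rho^+\neq x$, let $\rho^\circ$ be its part of degree $0$. Let
$R^\circ$ be the family of the $\rho^\circ$, and $K^\circ$ its Koszul complex on $\V^\circ$. A relation with $\rho^+=x$ has no part of degree $0$. Its part of degree $1$ has
the form $\sum_{a^+=x}a\rho_a$ with $\rho_a\in k\Gamma^\circ$. The $\rho_a$ define a map $\partial(L):L_{\rm rel}\to L_{\rm in}$.

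We grade $k[\V]\otimes\bigwedge\E(u)^*$ by giving degree $1$ to the coordinates of $b$ and to the Koszul generators of the relations which end in $x$. The differential does not
decrease this degree. So the elements of degree at least $m$ form an equivariant subcomplex $K_{\geq m}$, and
\begin{equation}\label{eq-graded}
K_{\geq m}/K_{\geq m+1}=K^\circ\otimes C^m,\qquad
C^m=\bigoplus_{i+j=m}\Sym^i(L_{\rm in}\otimes L_x^*)\otimes\bigwedge\nolimits^j(L_{\rm rel}\otimes L_x^*).
\end{equation}
Here $C^m$ is the part of degree $m$ of the Koszul complex of $\partial\otimes1$. Put $m_0=\kappa u_x+1$, and consider
$$0\longrightarrow K_{\geq m_0}\longrightarrow K\longrightarrow Q\longrightarrow0.$$
If $m_0\leq0$, then $Q=0$.

\smallskip
{\bf Step 1: $H^*_G(\V,Q\otimes F)=0$.} Consider the weights of the centre of $\GL(L_x)$. A coordinate function or Koszul generator of degree $0$ has weight $\geq0$, and one of degree
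$1$ has weight $\geq-1$. So the weights of $Q$ are at least $-\kappa u_x$. Those of $F$ are at least $u_xc_x(u)=u_x^2+\kappa u_x$. Hence all weights of $Q\otimes F$ are at least
$u_x^2>0$. A module without central weight zero has no cohomology.

\smallskip
{\bf Step 2: $K_{\geq m_0}$ is exact on $\V^S$.} Let $(L,b)\in\V^S$. The space $L_{\rm in}$ is spanned by the vectors $p(L)\ell$, placed in the summand of an arrow $a$ which ends in $x$,
where $\ell\in L_x$ and $p$ is a path in $\Gamma^\circ$ from $x$ to $a^-$. For such $a$ and $p$, the cycle $ap$ lies in $(R)$.

Consequently $b=0$ whenever $(L,b)$ satisfies all relations. So at a point with $b\neq0$ the complex $K$ is exact, and it coincides there with $K_{\geq m_0}$.

Now let $b=0$. We show that $\partial(L)$ is onto if $L$ satisfies $R^\circ$. Write $ap$ as a linear combination of products $p'\rho p''$ with paths $p',p''$, take the part of degree $1$, and
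compare the coefficients of the last arrow. This yields elements $\beta_\rho\in k\Gamma^\circ$, for $\rho^+=x$, such that
$$\sum_{\rho^+=x}\rho_{a'}\beta_\rho\;\equiv\;\delta_{aa'}\,p\pmod{(R^\circ)}\qquad\text{for all $a'$ ending in $x$.}$$
Hence $\partial(L)$ maps $(\beta_\rho(L)\ell)_\rho$ to the given vector $p(L)\ell$.

It follows that $K^\circ\otimes C^m$ is exact near $L$ for $m\geq m_0$. Indeed, if $L$ does not satisfy $R^\circ$, then $K^\circ$ is contractible near $L$. Otherwise $\partial$ is split surjective
near $L$, with kernel of rank $\kappa$. Then $C^m$ is homotopy equivalent to a shift of $\bigwedge^m(\ker\partial\otimes L_x^*)$, which is zero for $m>\kappa u_x$.

So in the stalk at $(L,0)$, a cycle of $K_{\geq m_0}$ is congruent to a boundary of $K_{\geq m_0}$ modulo $K_{\geq m}$, for every $m$. By Krull's intersection theorem it is a boundary.

\smallskip
{\bf Step 3: restriction to $\V^S$.} By induction, all nonzero dimension vectors with support in $S$ are negligible for $(\Gamma,R)$. For such vectors the pair $(\Gamma^\circ,R^\circ)$ has the same
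representation spaces, Koszul complexes and admissible modules, so they are negligible for this pair as well. Thus Lemma~\ref{lem-strata} applies to both pairs.

For the first pair, it shows that restriction to $\V^S$ is bijective on the $G_S$-equivariant cohomology of $K\otimes F$. For the second pair, it shows the same for $Q\otimes F$. To see this, push forward along
the affine map $\V\to\V^\circ$ and use \eqref{eq-graded}. The numbers $c_y(u)$, $y\in S$, agree for the two pairs. The weights of the terms of $C^m$ have nonnegative coordinates at all $y\in S$, so these terms
remain admissible after tensoring with $F$.

Hence restriction is bijective for $K_{\geq m_0}\otimes F$ too. By Step~2 we get $H^*_{G_S}(\V,K_{\geq m_0}\otimes F)=0$.

\smallskip
{\bf Conclusion.} Since $G=G_S\times\GL(L_x)$, the Hochschild--Serre spectral sequence gives $H^*_G(\V,K_{\geq m_0}\otimes F)=0$. Together with Step~1, this shows that $H^*_G(\V,K\otimes F)=0$.
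\end{proof}

\section{Equations via invariant theory}\label{sec-equations}

We return to the setting of Section~\ref{sec-algebra}, and write $G=G_S$, $\V=\V(v)$, $\E=\E(v)$ and $K=K(v)$.

\subsection{Invariant functions on $Y$}

Let $\mathfrak r\subset k[\V]^G$ be the ideal obtained as follows: take the $G$-invariant functions on $\V\times\E$ which vanish on $\V\times0$, and substitute the relations for the argument in $\E$.

\begin{lem}\label{lem-H0}
The natural map $k[\V]^G\to H^0_G(\V,K)$ is onto, with kernel $\mathfrak r$.
\end{lem}

\begin{proof}
Put $\Pi=k[\E]$, and let $\Pi_+$ be its augmentation ideal. The complex $K$ represents $k[\V]\otimes^{\mathbf L}_\Pi k$. It can therefore be computed, equivariantly, from any finite flat equivariant resolution of $k$.

Consider the normalized bar resolution with terms $\Pi\otimes\Pi_+^{\otimes j}$. Truncate it at a place $m\geq\max(2,\dim\E)$, so that its last term is the $m$-th syzygy $\Omega$. This is a graded free $\Pi$-module. Hence
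$\bar\Omega=\Omega\otimes_\Pi k$ has a resolution by the good modules $\Pi_+^{\otimes j}$, $j\geq m$. This resolution is finite in each degree, so the homogeneous components $\bar\Omega_i$ are good.

The module $k[\V]\otimes_\Pi\Omega$ has an exhaustive filtration with the good quotients $k[\V]\otimes\bar\Omega_i$. The other terms $k[\V]\otimes\Pi_+^{\otimes j}$ are good too. So no term has higher $G$-cohomology, and
$H^0_G(\V,K)$ is the cokernel of $(k[\V]\otimes\Pi_+)^G\to k[\V]^G$.
\end{proof}

Let $\pi:Y\to\rep_A(d)$ be the $G$-invariant morphism $L\mapsto eL$.

\begin{prop}\label{prop-quotient}
The restriction $k[\V]^G\to\Gamma(Y,\cO_Y)^G$ is onto, with kernel $\mathfrak r$. The map $\pi^*:k[\rep_A(d)]\to\Gamma(Y,\cO_Y)^G$ is onto, with kernel $I_M$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-Y}, the trivial module is $v$-admissible and $H^0_G(\V^S(v),K)=\Gamma(Y,\cO_Y)^G$. So the first statement follows from Theorem~\ref{thm-restriction} and Lemma~\ref{lem-H0}.

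Cycles act nilpotently on $B$-modules, and $Y$ is reduced. Hence the generators $\sigma_r(p)$ of Corollary~\ref{cor-frozen}.1 vanish on $Y$. The other generators restrict to functions in the image of $\pi^*$. So $\pi^*$ is onto.

The spectrum of $\Gamma(Y,\cO_Y)^G$ is thus a closed $\GL(d)$-stable subscheme of $\rep_A(d)$. It is connected, since every orbit closure contains the semisimple module. As $G$ is connected, all idempotent functions on $Y$ are invariant.
So $Y$ is connected, and being smooth it is irreducible. The open orbit of $L_M$ is therefore dense in $Y$. Its image under $\pi$ is $O_M$, so $\ker\pi^*=I_M$.
\end{proof}

Since $Y$ is smooth, the proposition shows in passing that $\overline O_M$ is normal. We will not use this fact.

\subsection{A representation over the quotient ring}

Let $J$ be the ideal generated by the equations listed in Theorem~\ref{thm-main}, with $\theta=0$ for bricks. Put $D=k[\rep_A(d)]/J$. We regard $N$ as an $A\otimes D$-module, with $N_i=D^{d_i}$.

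We define a representation $W$ of $\Gamma$ by free $D$-modules:
$$W_i=N_i\quad\text{for $i$ frozen},\qquad W_x=\bigoplus_{i\text{ frozen}}e_xBe_i\otimes_kN_i\quad\text{for $x\in S$.}$$
Let $a$ be an arrow with image $\bar a\in B$. If $a$ starts in a frozen vertex, it acts by $n\mapsto\bar an$ or by $n\mapsto\bar a\otimes n$, according as it ends in a frozen vertex or not. If it starts in $S$, it acts by
$b\otimes n\mapsto(\bar ab)n$ or by $b\otimes n\mapsto\bar ab\otimes n$, in the same two cases.

The representation $W$ need not satisfy the relations. Its dimension vector $w$ satisfies $w\geq v$, because $L_M$ is generated by $eL_M$. It has the following properties.

\begin{itemize}
\item[(W1)] A path with frozen ends acts in the same way as its image in $A$ acts on $N$.
\item[(W2)] A linear combination of cycles at $x$ inside $S$ acts by a nilpotent matrix with entries in $k$.
\item[(W3)] If $z$ is a linear combination of cycles at a vertex, then $\sigma_r(z)$ vanishes at $W$ for all $r\geq1$.
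\end{itemize}

The first two are immediate. By Theorem~\ref{thm-cited}.1 it suffices to check (W3) for a single cycle. If the cycle lies inside $S$, use (W2). Otherwise rotate it so that it starts in a frozen vertex. This does not change $\sigma_r$, and the claim
follows from (W1) and {\bf(E1)}.

\begin{prop}\label{prop-psi}
There is an algebra homomorphism $\psi:k[\V]^G\to D$ with $\psi(\mathfrak r)=0$, which maps the entries of each path with frozen ends to the entries of its action on $N$.
\end{prop}

\begin{proof}
Evaluation at $W$ is a homomorphism $k[\V(w)]^{G_S}\to D$. We first show that it factors through $k[\V]^G$. Let $x\in S$ correspond to $X$. By Corollary~\ref{cor-frozen}.2 we have to show that
$$\Delta(t)=\det\big(1+t\nu+t\alpha U\beta\big),$$
evaluated on $W_x$, has degree at most $v_X$. By (W2) we have $\det(1+t\nu)=1$, so
$$\Delta(t)=\det\big(1+t\,U\beta(1+t\nu)^{-1}\alpha\big).$$

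We interpret the three factors in $\cH$. The row $\alpha$ is a morphism $H_X\to(Q,Q)$, and so comes from a map $\alpha':P_0\to Q$. The column $\beta$ is a morphism $(Q',Q')\to H_X$, and so has the form $\varphi\beta'$ with $\beta':Q'\to P_1$. The element $\nu$ is a
nilpotent endomorphism of $H_X$, and so comes from a nilpotent $\theta\in\End(P_0)$ which preserves $\im\varphi$. By (W1),
$$\beta(1+t\nu)^{-1}\alpha=\beta'(N)\,\varphi(N)\big(1+t\theta(N)\big)^{-1}\alpha'(N).$$
With $U'=\alpha'(N)U\beta'(N)$, which is a matrix over $D$, we obtain
\begin{equation}\label{eq-delta}
\Delta(t)=\det\Big(1+t\,U'\varphi(N)\big(1+t\theta(N)\big)^{-1}\Big).
\end{equation}
By the Cauchy--Binet formula, this is a $D$-linear combination of $1$ and of the products of $t^s$ with the $s\times s$ minors of the matrix in {\bf(E2)}. If $X$ is not a brick, then {\bf(E2)} gives $\deg\Delta\leq v_X$.

If $X$ is a brick, then $\theta$ induces the zero map on $X$. So $\theta=\varphi\eta$ for some $\eta:P_0\to P_1$, and the entries of $\theta$ lie in $\rad A$. Apply Theorem~\ref{thm-cited}.1 to the quiver which has these entries as its arrows. Together with
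{\bf(E1)} it gives $\det(1+t\theta(N))=1$ in $D[t]$. Now \eqref{eq-delta} becomes
$$\Delta(t)=\det\big(1+t\,(\eta(N)+U')\,\varphi(N)\big).$$
This has degree at most $v_X$, by the rank condition for $\varphi$.

So we obtain $\psi$, and by (W1) it has the stated values on paths. It remains to show that $\psi(\mathfrak r)=0$. The space $\V\times\E$ is the representation space of the quiver $\Gamma$ with one extra arrow for each relation. By
Corollary~\ref{cor-frozen}.1, the invariants which vanish on $\V\times0$ form the ideal generated by those generators which involve an extra arrow.

After substitution of the relations, a generator of the first kind becomes an entry of an element of $(R)$ with frozen ends. It is mapped to zero by (W1). A generator of the second kind becomes $\sigma_r(z)$, for a linear combination $z$ of cycles. It is mapped to zero by (W3).
\end{proof}

\subsection{Proofs of the main results}

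\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Lemmas~\ref{lem-valid} and~\ref{lem-faithful}, we have $J\subset I_M$ and may assume that $M$ is faithful. Let $f\in I_M$. Write $f$ as a polynomial in the entries of matrices $a(N)$. Lifting the elements $a\in A=eBe$ to $k\Gamma$, we get a function
$\tilde f\in k[\V]^G$. It restricts to $\pi^*f=0$ on $Y$, so $\tilde f\in\mathfrak r$ by Proposition~\ref{prop-quotient}. By Proposition~\ref{prop-psi}, the class of $f$ in $D$ is $\psi(\tilde f)=0$. Thus $f\in J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rank}]
Let $\mathfrak a$ be the annihilator of $M$. If $d_i\neq0$, then $(A/\mathfrak a)e_i$ is a brick, so $e_i(\rad A)e_i\subset\mathfrak a$. As in Lemma~\ref{lem-faithful}, the equations {\bf(E1)} then follow from the rank conditions. Theorem~\ref{thm-main} gives the first
statement. The ideal of $\mathcal C_M$ contains the listed minors and is contained in $I_M$, so it equals $I_M$.

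In the three special cases, each indecomposable in $\Sub M$ is a predecessor of a summand of $M$ in a preprojective component. There are finitely many such modules, and they are bricks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-arc}]
The objects of $\Sub M$ are embeddings which satisfy the same bounds on $\alpha_1$ and $\beta_1$. So $M$ is sub-finite, by \cite[Section~2.5]{KS} and \cite{RS}.

Consider the map from $\overline O_M$ which remembers only the two operators. Its image lies in the closure of the orbit of $(N_\alpha,N_\beta)$. Let $Z$ be the preimage of this orbit, an open subset of $\overline O_M$, and let $Z_0$ be the scheme-theoretic fibre over $(N_\alpha,N_\beta)$.
The stabilizer $\Aut N_\alpha\times\Aut N_\beta$ is smooth and connected, and $\GL(d)\times Z_0\to Z$ is a torsor under it. Hence $Z_0$ is reduced and irreducible. It contains $G_f$ as an open subset, so $Z_0=\overline G_f$.

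The corresponding fibre in $\rep_\Lambda(d)$ is the vector space $\Hom_{k[T]}(N_\alpha,N_\beta)$. By Theorem~\ref{thm-main}, $Z_0$ is defined in it by {\bf(E1)} and {\bf(E2)}. The equations {\bf(E1)} restrict to zero, since the two operators are fixed and nilpotent.
\end{proof}

\subsection{Tangent spaces and an example}\label{sec-examples}

Tangent spaces of rank schemes are computed in \cite{RZ}. By Theorem~\ref{thm-rank}, that computation now decides smoothness of the orbit closure itself.

\begin{cor}
Let $M$ be as in Theorem~\ref{thm-rank}, and let $M'\in\overline O_M$. The quotient $T_{M'}\overline O_M/T_{M'}O_{M'}$ is the space of those extensions $0\to M'\to E\to M'\to0$ for which $\Hom(X,E)\to\Hom(X,M')$ is onto, for all indecomposable
$X\in\Sub M$ with $[X,M']=[X,M]$. The point $M'$ is smooth if and only if this space has dimension $[M',M']-[M,M]$.
\end{cor}

\begin{proof}
Tangent vectors to $\rep_A(d)$ at $M'$ are self-extensions $E$, and the split ones are tangent to the orbit. If $\rank\varphi(M')<v_X$, the minors of size $v_X+1$ vanish to order two at $M'$. If $\rank\varphi(M')=v_X$, they vanish on the tangent vector if and only if every
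element of $\ker\varphi(M')$ lifts to $\ker\varphi(E)$. Finally, $O_{M'}$ has codimension $[M',M']-[M,M]$ in $\overline O_M$.
\end{proof}

\begin{ex}
We deduce Weyman's theorem \cite{We}, in any characteristic. Let $M$ be a nilpotent $d\times d$ matrix of Jordan type $\lambda$, and let $N$ be the generic matrix. Tanisaki's equations say that for $0\leq s<d$, the minors of $y-N$ of size $d-s$ are divisible by
$y^{\lambda_{s+1}+\lambda_{s+2}+\cdots}$. They hold on $O_M$. We show that they imply {\bf(E1)} and {\bf(E2)}, and hence generate the ideal of $\overline O_M$.

Compute modulo Tanisaki's equations. They are equivalent to $\det(1+tN)=1$ together with the bound $\lambda_1+\cdots+\lambda_s-s$ for the degrees of the $s\times s$ minors of $(1+tN)^{-1}$. The case $s=1$ gives $N^{\lambda_1}=0$, so we may take $A=k[T]/(T^{\lambda_1})$.

For $X=k[T]/(T^j)$ we have $\varphi=T^j$ and $v_X=\sum_i\max(\lambda_i-j,0)$. For $\theta=T$, write
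$$N^j(1+tN)^{-1}=(-t)^{-j}\Big((1+tN)^{-1}-\sum_{i<j}(-tN)^i\Big).$$
By Laplace expansion, the $s\times s$ minors of this matrix have degree at most
$$\max_{0\leq r\leq s}\big(\lambda_1+\cdots+\lambda_r-r+(s-r)(j-1)\big)-js\;\leq\;v_X-s.$$
This is {\bf(E2)} for $\theta=T$.

Now let $\theta=p(T)$ with $p(0)=0\neq p'(0)$. The matrices $y-N$ and $p(y)-p(N)$ differ by an invertible factor over the power series ring in $y$. So $p(N)$ also satisfies Tanisaki's equations. Moreover, $N^j$ and $p(N)^j$ differ by an invertible factor. This gives {\bf(E1)} and
{\bf(E2)} for $p(T)$. The equations depend polynomially on the coefficients of $p$, so they also hold when $p'(0)=0$.
\end{ex}

\end{document}
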